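\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\thepart}{\Alph{part}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sD}{\mathscr{D}}
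\newcommand{\fa}{\mathfrak{a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\rto}{\rightsquigarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Small CM values of Bianchi cocycles]{Small CM values of \\ Bianchi rigid meromorphic cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article proves that the $p$-adic Borcherds products attached to a quadratic space of signature $(3,1)$ take algebraic values at the small CM points whose reflex field is unramified at $p$, as conjectured by Darmon, Gehrmann and Lipnowski. A power of each value lies in a ring class field, and Shimura's reciprocity law holds up to elementary factors.
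\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $(V,Q)$ be a quadratic space over $\Q$ of signature $(3,1)$, and let $p$ be an odd prime at which $V$ has a self-dual lattice. The {\em $p$-adic symmetric space} $X_p$ of $V$ consists of the isotropic lines in $V\otimes\C_p$ which are orthogonal to no isotropic line of $V\otimes \Q_p$. Write $\cM^\times$ for the multiplicative group of its rigid meromorphic functions. A {\em rigid meromorphic cocycle} is a class
$$ J\in H^1(\Gamma,\cM^\times),$$
for a $p$-arithmetic group $\Gamma$ of isometries of $V$, whose divisor is assembled in a prescribed way from the hyperplanes orthogonal to rational vectors. When $V$ is isotropic, $\Gamma$ is a Bianchi group with $p$ inverted.

These classes were introduced by Darmon, Gehrmann and Lipnowski \cite{DGL}, following the work of Darmon and Vonk \cite{DV} in signature $(2,1)$. They can be evaluated at certain special points of $X_p$, and the main conjecture of \cite{DGL} predicts that the values are algebraic and lie in class fields of the associated reflex fields. For definite spaces of rank three or four, statements of this kind come from the $p$-adic uniformisation of Shimura varieties. In signature $(3,1)$ the real symmetric space is hyperbolic three-space, and there is no Shimura variety to appeal to.

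The special points are of three kinds. The small RM points come from the theory of \cite{DV}. The other two kinds, small CM points and big ATR points, are new to signature $(3,1)$. A {\em small CM point} is a point $x\in X_p$ lying in $V_0\otimes\C_p$, for a positive definite plane $V_0\subset V$. Its reflex field is the imaginary quadratic field $K$ attached to $V_0$. The plane $V_1=V_0^\perp$ belongs to a real quadratic field $F$, a unit of $F$ gives an element $\gamma\in\Gamma$ fixing $x$, and
$$ J[x] := J(\gamma)(x)\in\C_p^\times.$$
To our knowledge, the only evidence so far for the algebraicity of these numbers is numerical: see \cite[Ch.~5]{DGL} and the more extensive calculations of Gehrmann, Guitart and Masdeu \cite{GGM}.

The aim of this article is to prove it when $p$ is unramified in $K$ and $J$ is a {\em $p$-adic Borcherds product}, the type of cocycle constructed in \cite{DGL}. Theorem \ref{thm:main} shows that {\em a power of $J[x]$ lies in a ring class field of $K$}. It also shows that the Galois group of $K$ permutes these values according to Shimura's reciprocity law, up to roots of unity and rational powers of $p$ and of the fundamental unit of $F$. There is no restriction on $V$, on the level, or on the class numbers involved. The big ATR points, and the small CM points at which $p$ ramifies, are not treated.

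Part \ref{part:theta} concerns the series
$$ \theta' = \sum_{v} \log_p(v)\, q^{Q(v)},$$
where $v$ runs over a coset of a lattice in $V_0\simeq K$. It is shown that $\theta'$ becomes a $p$-adic modular form, with poles at the cusps, after adding a series which behaves like a mock modular form. First order deformations of weight one forms were used to prove algebraicity theorems by Darmon, Pozzi and Vonk \cite{DPV} and by Daas \cite{Da}. Two deformations are needed here. One is the tangent vector to the eigencurve at a CM form, whose Fourier coefficients were computed by Darmon, Lauder and Rotger \cite{DLR}. The other is modular only after a mock modular form has been added to it. Corrections of this sort were found for shadows of higher weight in \cite{GKO}, \cite{BGK} and \cite{CC}.

Part \ref{part:bianchi} writes $\log_p J[x]$ in terms of $\theta'$, a modular function $f$, and Hecke's indefinite theta series $h$ of $V_1$. By Part \ref{part:theta}, the result depends on $f$ and $h$ only through their product. Factoring this product differently replaces $V_1$ by a {\em definite} plane, and turns $J[x]$ into a CM value of a rational function on a Shimura curve. The change of lattice is a variant of the embedding trick of Borcherds \cite{Bo}. Its archimedean model is the relation between weight one mock modular forms and CM values of Borcherds products due to Duke and Li \cite{DL}, Ehlen \cite{Eh} and Viazovska \cite{Vi}.

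\part{Deformations of theta series}
\label{part:theta}

Fix an isomorphism $\C\simeq\C_p$, and an imaginary quadratic field $K\subset\C_p$ in which $p$ is inert, with quadratic character $\chi$. Write $\log$ for the $p$-adic logarithm with $\log p=0$, and $\A$ for the ring of finite ad\`eles of $\Q$ away from $p$.

Let $X(N)$ be the modular curve of full level $N$ prime to $p$, with all its components. Let $S_k\subset M_k\subset M_k^!$ be the spaces of cuspidal, holomorphic and weakly holomorphic forms of weight $k$ and arbitrary level {\em prime to $p$}. Let $\cP$ be Katz's ring of $p$-adic modular forms over $\C_p$, of all weights and tame levels, and let $\cP^!$ be the ring obtained by allowing poles at the cusps. An element $a\in\Z_p^\times$ acts on it by an operator $[a]$, and $\cP_k$, $\cP_k^!$ denote the subspaces where $[a]=a^k$. A form $X\in\cP^!$ is said to have {\em weight $k$ and defect $\eta$} if
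$$ [a]X = a^k(X+\log(a)\,\eta) \qquad \mbox{for all } a\in\Z_p^\times.$$
We use Hida's theorems \cite{Hi} that the ordinary part of $\cP_k$ in a given tame level is finite-dimensional, and that for $k=2$ it consists of classical forms of level $\Gamma_0(p)$ at $p$. On the complementary summand, $U^nX\to0$ for each $X$.

All these spaces embed in the space of {\em formal series}, that is, of collections of Laurent series in $q^{1/N}$ indexed by the level $N$ structures on the Tate curve. The operator $U=U_p$, the Frobenius $\varphi$ and the tame diamond operators $\delta=\langle p\rangle$ and $S=\langle -p\rangle$ act on formal series, preserve $\cP^!$, and commute with $\GL_2(\A)$. They are normalised to be the usual operators on $\Gamma_1(N)$, where $\varphi$ is $q\mapsto q^p$. One has $U(\varphi X\cdot Y)=X\cdot UY$, and in weight $k$,
$$ T_p=U+p^{k-1}\delta\varphi, \qquad S=(-1)^k\delta.$$
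Set $\bU:=S^{-1}U^2$ and $X^{[p]}:=X-\varphi UX$. In weight one,
\begin{equation}
\label{eqn:Tp}
(\bU-1)\varphi = S^{-1}T_p.
\end{equation}

Let $L$ be an even $\Z[1/p]$-lattice of rank $2k$, with discriminant module $D=L^\vee/L$. Only two cases will occur: either $k=1$ and $L\otimes\Q_p$ is $K_p$ with its norm form, or $k=2$ and $L\otimes\Q_p$ is split. A form of {\em type $D$} is a tuple $(X_\beta)_{\beta\in D}$ of forms of weight $k$, supported on the component of $X(N)$ containing $\infty$, which transforms under $\SL_2(\Z/N\Z)$ by the Weil representation. The matrix ${\rm diag}(p^{-1},p)$ sends $X_\beta$ to $(-1)^kX_{\beta/p}$. Hence, if $X$ has coefficients $a(m,\beta)$ at $\infty$, then
\begin{equation}
\label{eqn:U-coeff}
\bU X \mbox{ has coefficients } a(p^2m,p\beta).
\end{equation}
Likewise, when $k=1$, the relation $a(pm,\beta)=a(m/p,\beta/p)$ means that $T_pX=0$. It holds for the theta series taken over the self-dual lattice of $L\otimes\Q_p$, since a vector of norm divisible by $p$ is then itself divisible by $p$.

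If $L$ is positive definite and $\Phi_p$ is a continuous, compactly supported function on the vectors of integral norm in $L\otimes\Q_p$, then
\begin{equation}
\label{eqn:p-adic-theta}
X_\beta=\sum_{v\in\beta}\Phi_p(v)\,q^{Q(v)}
\end{equation}
is a form of type $D$ in $\cP$, on which $[a]$ acts by replacing $\Phi_p(v)$ with $a^k\Phi_p(av)$. This is classical for locally constant $\Phi_p$, and follows in general by taking uniform limits.

Finally, the following result from \cite{BD} will be needed.

\begin{theorem*}[Bella\"iche, Dimitrov]
Let $g$ be a cuspidal newform of weight one and level $N$ prime to $p$, whose Hecke polynomial at $p$ has distinct roots $\alpha$ and $\beta$. The eigencurve of tame level $N$ is smooth at $g_\alpha=g-\beta\varphi g$, and its completed local ring there is topologically generated by the $T_\ell$ with $\ell\nmid Np$.
\end{theorem*}

Thus some $t=T_{\ell}-a_{\ell}(g)$ is a local parameter, and the Hida family through $g_\alpha$ has a Taylor expansion $\sum g^{(j)}t^j$, where
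$$ g^{(j)}\in\cP, \qquad g^{(0)}=g_\alpha, \qquad t\,g^{(j)}=g^{(j-1)}.$$
Let $e$ be the ramification index over weight space. The generalised eigenspace $E$ of $g_\alpha$ in $\cP_1$, in level $\Gamma_1(N)$, is spanned by $g^{(0)},\ldots,g^{(e-1)}$. The form $g^{(e)}$ has weight one and defect a multiple of $g_\alpha$.

\section{CM forms}
\label{sec:cm}

Call $Z\in\cP$ {\em completable} if $Z=G^{[p]}$ for some $G\in\cP^!$, of weight one and with defect in $M_1$, such that $(\bU-1)G\in M_1^!$. This section shows that the derivatives of Hecke's theta series are completable. The first lemma is a filtration argument in the manner of Serre.

\begin{lemma}
\label{lemma:poles}
If $Y\in\cP_1^!$ and $T_pY\in M_1^!$, then $Y\in M_1^!$.
\end{lemma}
\begin{proof}
Work in a fixed level, with integral forms. Since the open modular curve is affine, $\cP_1^!/M_1^!$ is the $p$-adically completed module of polar parts at the supersingular points. This is a completed free $\cO_{\C_p}$-module, so it suffices to show that $T_p$ is injective on polar parts in characteristic $p$.

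Suppose that the largest order of a supersingular pole of $Y$ is $m\geq1$, and let $A$ be the Hasse invariant. The form $\varphi Y$ is the Frobenius pullback of $Y$ divided by $A$, so it has a pole of order $pm+1$. The form $A^mY$ has weight at least two and no supersingular poles, and $U$ agrees with the Hecke operator at $p$ on such forms. So the poles of $UY$ have order at most $m$, and $T_pY=UY+\delta\varphi Y$ has a pole of order $pm+1$.
\end{proof}

Let $g=\sum a_nq^n$ be as in the theorem above. By Bruinier and Funke \cite[\S3]{BF}, there is a harmonic Maass form $\widehat M$ of weight one, with the level and character of $g$, whose non-holomorphic part is $\sum a_n\Gamma(0,4\pi ny)q^{-n}$. We also use their result that a harmonic Maass form with non-zero cuspidal shadow has a pole at some cusp. Let $M$ be the formal series given by the holomorphic parts of $\widehat M$, and put $M_\alpha=M-\beta\varphi M$. Then $(T_n-a_n)M\in M_1^!$ for all $n$.

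\begin{lemma}
\label{lemma:mock}
There is a form $Y\in\cP^!$, of weight one and defect $wg_\alpha$ for some $w\in\C_p$, such that $X=Y-M_\alpha$ has no poles and $g_\alpha+\varepsilon X$ is a normalised formal Hecke eigenform of weight $1+w\varepsilon$ over $\C_p[\varepsilon]/(\varepsilon^2)$.
\end{lemma}
\begin{proof}
Work with the level and character of $g$. Let $I$ be the ideal of $g_\alpha$ in the polynomial algebra on all the Hecke operators, with $U$ at $p$. Since $(U-\alpha)M_\alpha=(T_p-a_p)M$, we have $IM_\alpha\subset\cP_1^!$. The ordinary locus is affine, so some $Y_0\in\cP_1^!$ has the same polar parts as $M_\alpha$. Then $I(Y_0-M_\alpha)\subset\cP_1$.

The space $\cP_1$ is the direct sum of $E$ and of finitely many Hecke modules $W$, on each of which some $T\in I$ is bijective. These are the other ordinary generalised eigenspaces, and the non-ordinary part, where $T=U-\alpha$ will do. Modify $Y_0$ by an element of $W$ so that $T(Y_0-M_\alpha)$ has no $W$-component. By commutativity, the same then holds for every element of $I$. We may therefore assume that $I(Y_0-M_\alpha)\subset E$.

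Subtracting from $Y_0$ a combination of $g^{(1)},\ldots,g^{(e)}$ now gives a form $Y$ with $tY=tM_\alpha$ and with defect a multiple of $g_\alpha$. For each $T\in I$, the element $TY-TM_\alpha$ of $E$ is killed by $t$, and is therefore a multiple of $g_\alpha$. These relations say that $g_\alpha+\varepsilon X$ is an eigenform. It is normalised by subtracting a multiple of $g_\alpha$ from $Y$.
\end{proof}

Let $\psi$ be a ray class character of $K$ of conductor prime to $p$. Let $\lambda$ belong to the two-dimensional space $\Hom_{\rm cts}(G_K,\C_p)$, viewed as a function on ideals prime to $p$. Write $\psi'$ and $\lambda'$ for their conjugates, and set
$$ Z_{\psi,\lambda}:=\sum_{(\fa,Np)=1}\psi(\fa)\lambda(\fa)\,q^{\Nm\fa}.$$

\begin{proposition}
\label{prop:cm}
There is an $N$ prime to $p$, divisible by the discriminant of $K$ and the conductor of $\psi$, such that $Z_{\psi,\lambda}$ is completable for every $\lambda$.
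\end{proposition}
\begin{proof}
Write $X^\pm$ for the part of $X$ supported on the exponents $n$ prime to $N$ with $\chi(n)=\pm1$. This is a combination of twisting operators of level prime to $p$. It acts on classical, harmonic and $p$-adic forms and on formal series, and preserves the absence of poles. Since $\chi(p)=-1$, both $U$ and $\varphi$ interchange the two signs.

Suppose first that $\psi=\xi\circ\Nm$ for a Dirichlet character $\xi$ modulo $N$. Then $Z_{\psi,\lambda}$ depends only on $\lambda+\lambda'$, so we may take $\lambda=\frac12\log\Nm$. The series
$$ X=\sum_{(n,N)=1}\xi(n)\sum_{d|n,\ p\nmid d}\chi(d)\log(d)\,q^n$$
is the derivative at weight one of an Eisenstein family, and $UX=\xi(p)X$. The form $G=X^+$ is fixed by $\bU$, and its defect is the theta series $\sum_{(\fa,N)=1}\psi(\fa)q^{\Nm\fa}$. The symmetry $d\leftrightarrow n/d$ shows that $G^{[p]}=Z_{\psi,\lambda}$.

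Otherwise $\psi\neq\psi'$, and $g=\sum\psi(\fa)q^{\Nm\fa}$ is a cuspidal newform with $\beta=-\alpha$. Let $N$ be its level. We have $g^-=0$ and $g_\alpha^+=g^+$. Because $\chi(-1)=-1$, the series $M^+$ is weakly holomorphic, while $\widehat M^-$ has non-zero shadow. For $(a,b)\in\C_p^2$, put
$$ X=ag^{(1)}+b(Y-M_\alpha), \qquad G=(ag^{(1)}+bY)^+-bM^+=X^+-b\beta\,\varphi (M^-).$$
Then $g_\alpha+\varepsilon X$ is a normalised formal eigenform of some weight $1+w\varepsilon$, and $G\in\cP^!$ has weight one and defect $wg^+$. As $S$ acts by $\alpha^2$, the series $(\bU-1)X^+$ is a multiple of $g^+$. It follows from \eqref{eqn:Tp} that $(\bU-1)G\in M_1^!$. Hence $Z:=G^{[p]}=(X^+)^{[p]}$ lies in $\cP$ and is completable.

We identify $Z$ through its Galois deformation, as is done in \cite[\S2.2]{DLR} for the derivative of the Hida family. Remove from $g_\alpha+\varepsilon X$ the exponents not prime to $Np$. The resulting eigenform and its twist by $\chi$ agree modulo $\varepsilon$, so their average $(g^+)^{[p]}+\varepsilon Z$ is again an eigenform. It is a $p$-adic modular form, and so gives rise to a deformation of the irreducible Galois representation of $g$ to $\C_p[\varepsilon]$. The trace of this deformation vanishes at the inert primes, hence outside $G_K$. It is therefore induced from a character $\psi(1+\varepsilon\lambda)$. Comparing Euler factors and determinants gives
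$$ Z=Z_{\psi,\lambda}, \qquad \lambda+\lambda'=w\log\Nm.$$

It remains to show that the linear map $(a,b)\mapsto\lambda$ is injective. Suppose that $\lambda=0$. Then $w=0$ and $G=\varphi Y'$, where
$$ Y'=UG=U(X^+)-b\beta M^-\in\cP_1^!.$$
By \eqref{eqn:Tp} and Lemma \ref{lemma:poles}, $Y'$ is weakly holomorphic. The harmonic form $Y'+b\beta\widehat M^-$ has no poles, so $b=0$. Now $Y'$ is holomorphic, and $Y'^{[p]}=\alpha(X^-)^{[p]}$. Therefore $(X^++X^-)^{[p]}$ is a classical form. The operator $t$ sends it to $a(g^+)^{[p]}$, which is killed by $t$. Since $t$ is semisimple on classical forms, $a=0$.
\end{proof}

\section{The general case}
\label{sec:general}

Let $V_0$ be the space $K$ with the form $Q=a_0\Nm$, where $a_0>0$ is a rational $p$-adic unit. Let $L_0\subset V_0$ be an even $\Z[1/p]$-lattice with discriminant module $D_0$. By \eqref{eqn:p-adic-theta}, the series
$$ Z_\beta=\sum_{v\in\beta\cap\cO_{K_p}^\times}\log(v)\,q^{Q(v)}$$
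make up a $p$-adic form of type $D_0$, killed by $U$. Define the formal series $\theta':=\sum_{j\geq0}(S\varphi^2)^jZ$. It satisfies $\bU\theta'=\theta'$ and $\theta'^{[p]}=Z$, and its expansion at $\infty$ is
$$ \theta'_\beta=\sum_{v\in\beta\cap\cO_{K_p},\ v\neq0}\log(v)\,q^{Q(v)}.$$

\begin{theorem}
\label{thm:completion}
For each $\beta\in D_0$ there is a formal series $\Xi_\beta$, with $T_p\Xi_\beta\in M_1^!$, such that $\theta'_\beta+\varphi\Xi_\beta$ belongs to $\cP^!$ and has weight one and defect in $M_1$.
\end{theorem}
\begin{proof}
It is enough to show that $Z_\beta$ is completable. Indeed, if $G^{[p]}=Z_\beta$, then $G-\theta'_\beta$ has the form $\varphi\Xi_\beta$, and \eqref{eqn:Tp} gives $T_p\Xi_\beta=S(\bU-1)G$.

The completable forms make up a $\GL_2(\A)$-stable vector space. It contains the space $\cC$ of all $\eta^{[p]}$ with $\eta\in M_1$ and $T_p\eta=0$. Let $\cS$ be the space of Schwartz functions on $(K\otimes\A)\times\A^\times$. It carries the extended Weil representation of $\GL_2(\A)$ (see \cite[\S I]{Wa}), and the commuting action $(s\Phi)(v,u)=\Phi(s^{-1}v,\Nm(s)u)$ of $(K\otimes\A)^\times$. The rule
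$$ Z(\Phi)=\sum_{v,u}\Phi(v,u)\log(v)\,q^{u\Nm(v)},$$
where $v\in K^\times$ and $u\in\Q_{>0}$ run over the units at $p$, defines a $\GL_2(\A)$-equivariant map $\cS\to\cP/\cC$. Its image contains $Z_\beta$.

If $s\in K^\times$ is a unit at $p$, then $Z(s\Phi)-Z(\Phi)$ is $\log(s)$ times an element of $\cC$. So $s\mapsto Z(s\Phi)\in\cP/\cC$ factors through a ray class group, and $Z(\Phi)$ is a finite sum of its components for ray class characters $\psi$. The $\psi$-component factors through the corresponding space of coinvariants of $\cS$. This is an irreducible representation of $\GL_2(\A)$: its local factors are the dihedral representations of \cite[Thm.~4.6]{JL} at the non-split primes, and twists of unitary principal series at the split primes.

The vector whose theta series is $\sum_{(\fa,N)=1}\psi(\fa)q^{\Nm\fa}$ is non-zero in this representation. Its image in $\cP/\cC$ is $Z_{\psi,\lambda}$, where $\lambda$ is given by $\log$ on principal ideals. Hence the image of $\cS$ is generated under $\GL_2(\A)$ by forms $Z_{\psi,\lambda}$, and Proposition \ref{prop:cm} completes the proof.
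\end{proof}

\section{A residue formula}
\label{sec:residue}

For a sequence $(s_k)$ in $\C_p$, write $s_k\rto s$ if there are finitely many rational numbers $r_i$, with sum $1$, such that $\sum r_is_{k+i}\to s$ as $k\to\infty$. This {\em regularised limit} is unique, linear and invariant under shifts.

Let $X_0$ be the curve obtained from $X(N)$ by adding a $\Gamma_0(p)$-structure. A rational function $f$ on $X_0$ is called {\em admissible} if its poles are among the cusps above $\infty$ and it vanishes at the cusps above $0$. Forms on $X_0$ are identified with their formal series at the cusps above $\infty$. Write $\Res X$ for the sum of the constant terms of a formal series $X$. Then $\Res\circ\,U=\Res$. By the residue theorem, $\Res$ vanishes on $M_2^!$, and
\begin{equation}
\label{eqn:residue}
\Res(f\eta)=0 \quad\mbox{if $f$ is admissible and $\eta$ is holomorphic of weight two on $X_0$.}
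\end{equation}
The level $N$ is always taken large enough for the forms under discussion.

\begin{lemma}
\label{lemma:vanishing}
If $f$ is admissible and $X\in\cP^!$ has weight two and defect $\eta\in S_2$, then $\Res(f\cdot\bU^kX)\rto0$.
\end{lemma}
\begin{proof}
The eigenvalues of $\bU$ on $p$-old cusp forms of weight two are algebraic of absolute value $p$. So $P(\bU)\eta=0$ for some $P\in\Q[T]$ with $P(1)=1$. For large $j$, the form $\bU^jP(\bU)X$ has no poles and lies in $\cP_2$. Its ordinary part is classical and contributes nothing, by \eqref{eqn:residue}. The iterates of $\bU$ on the remaining part tend to zero.
\end{proof}

Let $\Tr$ be the trace from $X_0$ to $X(N)$ along the second degeneracy map, normalised to agree with $T_p$ on forms of level $N$. On formal series,
$$ \Tr\eta=U\eta+\eta_0,$$
where $\eta_0$ is the contribution of the cusps above $0$. Thus $\eta_0=p^{k-1}\delta\varphi\eta$ if $\eta$ has level $N$ and weight $k$. Also $(f\eta)_0=f^0\eta_0$, where $f^0$ is the expansion of the function $f$ at those cusps.

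\begin{proposition}
\label{prop:residue}
Let $f$ be admissible, and let $h\in S_1$ satisfy $T_ph=0$. Then
$$ \Res\big(f\cdot\bU^k(\theta'_\beta h)\big)\rto-\Res\big(\Xi_\beta\cdot\Tr(fh)\big).$$
\end{proposition}
\begin{proof}
Put $\Xi=\Xi_\beta$ and $Y_k=\bU^k(\varphi\Xi\cdot h)$. By Theorem \ref{thm:completion}, Lemma \ref{lemma:vanishing} applies to $(\theta'_\beta+\varphi\Xi)h$. So it suffices to prove that $\Res(fY_k)$ tends to $\Res(\Xi\cdot\Tr(fh))$.

The relations $Uh=-\delta\varphi h$ and $U\Xi=T_p\Xi-\delta\varphi\Xi$ give
$$ UY_0=-\Xi\cdot\delta\varphi h, \qquad Y_1=Y_0+H, \qquad\mbox{where } H=-(\delta^{-1}T_p\Xi)\cdot h\in M_2^!.$$
Hence $Y_k-Y_0=H_k:=\sum_{i<k}\bU^iH$ is a weakly holomorphic form on $X_0$. We have $U^jH=T_{p^j}H-p\delta\varphi T_{p^{j-1}}H$, and $\Tr\circ\,p\varphi=p+1$ on $M_2^!$. It follows that
$$ \Tr U^jH=T_{p^{j+1}}H-\delta T_{p^{j-1}}H, \qquad \Tr H_k=\delta^{1-k}T_{p^{2k-1}}H,$$
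with the convention $T_{p^{-1}}=0$. The vanishing of $\Res\Tr(fH_k)$ now reads
$$ \Res(fY_k)=\Res(fY_0)-\Res(f^0\,UY_0)+\Res(f^0\,UY_k)-\Res(f^0\Tr H_k).$$
The series $f^0$ has bounded coefficients and only positive exponents. The third term on the right vanishes for large $k$, because $Y_k$ then has no poles. The fourth tends to zero, because in $T_{p^j}H=\sum_i(p\delta\varphi)^iU^{j-i}H$ only the terms with $j-i$ bounded have poles. The first two add up to
$$ \Res\big(\Xi\cdot U(fh)\big)+\Res\big(\Xi\cdot f^0\,\delta\varphi h\big)=\Res\big(\Xi\cdot\Tr(fh)\big). \qedhere$$
\end{proof}

An {\em input for $D$} is a tuple $f=(f_\beta)_{\beta\in D}$ of admissible functions transforming by the dual of the Weil representation. If $X$ has type $D$, write $\{f,X\}$ for the constant term at $\infty$ of $\sum f_\beta X_\beta$. By equivariance, this is a fixed non-zero multiple of $\sum\Res(f_\beta X_\beta)$. The right-hand side in Proposition \ref{prop:residue} is linear in the product $fh$, which gives the main result of Part \ref{part:theta}.

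\begin{corollary}
\label{cor:product}
Let $h$ and $h^\flat$ be cusp forms of weight one killed by $T_p$, of types $D_1$ and $D_2$. Let $f$ and $f^\flat$ be inputs for $D_0\oplus D_1$ and $D_0\oplus D_2$ such that
\begin{equation}
\label{eqn:same-product}
\sum_{\beta_1\in D_1}f_{\beta_0,\beta_1}h_{\beta_1}=\sum_{\beta_2\in D_2}f^\flat_{\beta_0,\beta_2}h^\flat_{\beta_2} \qquad\mbox{for all } \beta_0\in D_0.
\end{equation}
Then $\{f,\bU^k(\theta'\otimes h)\}$ and $\{f^\flat,\bU^k(\theta'\otimes h^\flat)\}$ have the same regularised limit.
\end{corollary}

\part{Bianchi cocycles}
\label{part:bianchi}

Let $V$ be as in the introduction, and let $L\subset V$ be an even $\Z[1/p]$-lattice with discriminant module $D$. Let $\Gamma$ be a congruence subgroup of $\Spin(V)$ preserving $L$ and acting trivially on $D$. Shrinking $\Gamma$ only raises special values to a power, so nothing is lost by working in the spin group.

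Let $c(m,\beta)$ be integers, almost all zero, indexed by $\beta\in D$ and the positive $p$-integral $m\equiv Q(\beta)$. Set $c(v)=c(Q(v),v+L)$ for $v\in L^\vee$, and $c(v)=0$ otherwise. For $X$ of type $D$ with coefficients $a(m,\beta)$, set $c(X)=\sum c(m,\beta)a(m,\beta)$. Fix a negative vector $v_\infty\in V\otimes\R$ orthogonal to no non-zero rational vector. The {\em Kudla--Millson divisor} attached to $c$ is the class of the cocycle
$$ \sD_c(g)=\sum_v n_v(g)\,\Delta_v, \qquad n_v(g)=\frac{c(v)}{2}\big({\rm sgn}\langle v,gv_\infty\rangle-{\rm sgn}\langle v,v_\infty\rangle\big),$$
where $\Delta_v\subset X_p$ is the divisor orthogonal to $v$. A rigid meromorphic cocycle is a class $J\in H^1(\Gamma,\cM^\times)$ with such a divisor. It is called a {\em $p$-adic Borcherds product} if $c$ can be chosen so that
$$ (\dag)\qquad c(\eta)=0 \mbox{ for all weight two cusp forms $\eta$ of type $D$ on $\Gamma_0(p)$ with } \bU\eta=\eta.$$
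These $\eta$ are the $p$-new forms, and $(\dag)$ amounts to finitely many linear conditions on $c$. The cocycles constructed in \cite[Ch.~3]{DGL} come from linear relations among the Fourier coefficients of weight two forms on $\Gamma_0(p)$, and are thus of this kind.

Let $x$ be a small CM point, with $V=V_0\oplus V_1$, $K$ and $F$ as in the introduction, and assume that $p$ is unramified in $K$. Since $x\in X_p$, both planes are anisotropic at $p$. Since $V$ has a self-dual lattice, $p$ is inert in both $K$ and $F$, and the norms in the two planes have valuations of the same parity. The following operations affect neither $\sD_c$ nor $(\dag)$:
\begin{itemize}
\item[(a)] multiplying $Q$ by $p$ (the operator $U$ carries the $p$-new forms for $pQ$ to those for $Q$);
\item[(b)] replacing an index $(p^2m,p\beta)$ by $(m,\beta)$;
\item[(c)] shrinking $L$ (summing over cosets carries forms for a sublattice to forms for $L$).
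\end{itemize}
We may therefore assume that $L=L_0\oplus L_1$ with $L_i\subset V_i$, that $c$ is supported on $\ord_p m\in\{0,1\}$, and that the lattices $\Lambda_i$ of vectors of integral norm in $V_i\otimes\Q_p$ are self-dual. Identify $V_0$ with $(K,a_0\Nm)$, as in \S\ref{sec:general}, in such a way that $\langle v,x\rangle$ is proportional to the component $v_0\in K\subset\C_p$ of $v$.

Identify also $\Lambda=\Lambda_0\oplus\Lambda_1$ with $(M_2(\Z_p),\det)$. By strong approximation, $\Gamma$ is a dense subgroup of $\SL_2(\Q_p)^2$. The space $X_p$ is the product $\cH_p\times\cH_p$ of two Drinfeld half planes. Representing points of $\cH_p$ by column vectors, $\Delta_v$ is the zero locus of
$$ v(z):=\det(z_1,vz_2).$$
Scale $x=(x_1,x_2)$ so that $v(x)=v_0$. Let $\gamma\in\Gamma$ be an element of infinite order acting trivially on $V_0$. Then $\gamma x=(\omega x_1,\omega^{-1}x_2)$, where $\omega^2$ is a unit of $F$.

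The Picard group of $X_p$ is trivial \cite[\S1.1]{GS}, so $J$ has a representative with divisor exactly $\sD_c$. The point $x$ is assumed to be {\em regular}: no $\Delta_v$ with $v\in V_1$ occurs in $\sD_c(\gamma)$. We set $J[x]:=J(\gamma)(x)$. Another choice of $\gamma$ changes this by a rational power and a root of unity.

\section{The indefinite product}
\label{sec:indefinite}

Let $v_+,v_-\in V_1\otimes\R$ be the limiting directions of $\gamma^nv_\infty$ as $n\to\pm\infty$. For $v\in V_1$, put $s(v)=\frac12({\rm sgn}\langle v,v_+\rangle-{\rm sgn}\langle v,v_-\rangle)$. This is $\pm1$ on the two components of the set of positive vectors, and zero elsewhere. By Hecke \cite{He},
$$ h_\beta=\sum_{v\in(\beta\cap\Lambda_1)/\gamma^\Z}s(v)\,q^{Q(v)}$$
is a cusp form of weight one and type $D_1$. It is killed by $T_p$. The goal of this section is to express $\log J[x]$ in terms of $\theta'\otimes h$, using only the divisor of $J$.

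Let $y=(a,b)$ run over the pairs of vertices of the Bruhat--Tits tree, and let $o$ be the standard pair, which is fixed by $\gamma$. For an abelian group $R$, let $W(R)$ be the $\Gamma$-module of $R$-valued functions of $y$. It carries the adjacency operators $A_1$ and $A_2$ of the two trees.

\begin{lemma}
\label{lemma:P}
There is an even polynomial $P\in\Z[T]$, with $P(p+1)\neq0$, such that $P(A_1)$ annihilates $H^1(\Gamma,W(R))$ for every $R$.
\end{lemma}
\begin{proof}
By Shapiro's lemma this group is $\Hom(H,R)$, where $H$ is the direct sum of the abelianisations of four arithmetic groups $\Gamma_y$. As $H$ is finitely generated, it suffices to show that $(p+1)^2$ is not an eigenvalue of the Hecke operator $A_1^2$ on $H^1(\Gamma_y,\C)$. This space is accounted for by non-constant cusp forms and by Eisenstein series attached to unitary characters (see \cite{Ha}; in the cocompact case this is Matsushima's formula). By strong approximation, their components at the first factor $\SL_2(\Q_p)$ are non-trivial unitary representations. Among unitary representations, only the trivial one has the eigenvalue $(p+1)^2$.
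\end{proof}

Let $d_y(v)$ be the distance from $a$ to $vb$. For $g\in\Gamma$, consider the finite products
$$ R_j(g)_y=\prod_{d_y(v)\leq j}v(z)^{n_v(g)}, \qquad E_j(g)_y=J(g)/R_j(g)_y.$$
These are $\Gamma$-cocycles with values in families of bihomogeneous functions indexed by $y$. Letting the $A_i$ act multiplicatively, a count of neighbours gives, for $j\geq1$,
\begin{equation}
\label{eqn:recursion}
A_1R_j=A_2R_j=R_{j+1}R_{j-1}^{\,p}.
\end{equation}

Let $w(g)(y)$ be the valuation of the Gauss norm of $J(g)$ above $y$. It can be computed from the function $z_1\mapsto J(g)(z_1,z_2)$, for a sufficiently general $z_2$ above $b$. Each $\Delta_v$ gives this function a zero or pole above the vertex $vb$. Recall that the valuation of such a function has an integer slope along each edge, and that the slopes leaving a vertex add up to minus the degree of the divisor above it. Hence
\begin{equation}
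\label{eqn:laplace}
(p+1-A_1)w(g)(y)=\sum_{d_y(v)=0}n_v(g)=(p+1-A_2)w(g)(y).
\end{equation}
Modulo $\Z$, the cocycle $w$ is a homomorphism from the finitely generated group $\Gamma$ to $\Q/\Z$. After raising $J$ to a power, we may assume that $w$ takes values in $W(\Z)$.

Let $\cA_r(a)\subset\cH_p$ be the affinoid above the ball of radius $r$ about $a$, and put $\cA_r(y)=\cA_r(a)\times\cA_r(b)$. By a lemma of van der Put (see \cite[Cor.~1.2]{GS}), an invertible bihomogeneous function on $\cA_r(y)$ can be written as
$$ C\cdot(1+u)\cdot\prod_{B}\ell_B(z_1)^{\mu_1(B)}\prod_{B'}\ell_{B'}(z_2)^{\mu_2(B')}, \qquad C\in\C_p^\times,\quad |u|<1.$$
Here $B$ and $B'$ run over the discs complementary to $\cA_r(a)$ and $\cA_r(b)$, and $\ell_B$ is a linear form vanishing in $B$. The {\em exponents} $\mu_1,\mu_2$ are uniquely determined. By the Mittag-Leffler decomposition, $u$ is constant modulo $p^{r-r_0}$ on $\cA_{r_0}(y)$.

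\begin{lemma}
\label{lemma:exponents}
If $j\geq2r$, then $E_j(g)_y$ is invertible on $\cA_r(y)$. Its exponents are $\mu_i=\sigma_i(w(g))_y$, where for any $w\in W(\Z)$,
$$ \sigma_1(w)_y(B)=\sum_{a'}\big(w(a',b)-w(a'',b)\big),$$
and $\sigma_2$ is defined symmetrically. The sum is over the vertices $a'$ at distance $j+1$ from $a$ in the direction of $B$, and $a''$ is the neighbour of $a'$ nearest to $a$.
\end{lemma}
\begin{proof}
The divisor $\Delta_v$ misses $\cA_r(y)$ when $d_y(v)>2r$, which gives the first claim. Fix a general $z_2$ above $b$, and consider the slope of $J(g)$ on the edge leading from $\cA_r(a)$ into $B$. It equals $\mu_1(B)$ plus the degree of the divisor of $R_j(g)_y$ in $B$. By the rule for slopes, summed over the vertices beyond this edge and within distance $j$ of $a$, it also equals that degree plus the displayed sum.
\end{proof}

\begin{proposition}
\label{prop:indefinite}
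There are $e\in\Q$ and $d\in\Q^\times$, with $d$ depending only on the $n_v(\gamma)$ for $v\in V_1$, such that
$$ c\big(\bU^k(\theta'\otimes h)\big)\rto\log J[x]+e\log\omega-\log d.$$
\end{proposition}
\begin{proof}
We first evaluate $R_{2k+1}(\gamma)_o$ at $x$. On the support of $c$, the condition $d_o(v)\leq2k+1$ means that $v\in p^{-k}\Lambda$. By regularity, the factors with $v\in V_1$ multiply to a constant $d\in\Q^\times$, independent of $k$. If $v\in V_0$, then $n_v(\gamma)=0$. For the other $v=v_0+v_1$, the number $v(x)=v_0$ is constant on the $\gamma$-orbit of $v$, and the sum of the $n_v(\gamma)$ over this orbit telescopes to $c(v)s(v_1)$. By \eqref{eqn:U-coeff},
\begin{equation}
\label{eqn:R-at-x}
\log R_{2k+1}(\gamma)_o(x)=c\big(\bU^k(\theta'\otimes h)\big)+\log d.
\end{equation}

Now take $j=2k+1$ large and $r=k-\deg P$. By \eqref{eqn:recursion}, $P(A_1)E_j=P(A_2)E_j$, and this cocycle $E'$ is invertible on the $\cA_r(y)$. The operator $A_2$ does not move the first vertex, and the exponents in $z_1$ do not vary with $z_2$. So the first exponents of $E'$ are $\sigma_1(P(A_2)w)$. Similarly, the second are $\sigma_2(P(A_1)w)$. By \eqref{eqn:laplace} and Lemma \ref{lemma:P}, $P(A_1)w=P(A_2)w$ is the coboundary of some $w_0\in W(\Z)$, independent of $j$.

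Let $\Pi_y$ be a product of linear forms with exponents $\sigma_i(w_0)_y$. The quotient of $E'$ by the coboundary of $\Pi$ has trivial exponents. Fix $r_0$ so that $x\in\cA_{r_0-\deg P}(o)$. On the $\cA_{r_0}(y)$, the quotient reduces to a cocycle with values in $W(\C_p^\times/(1+p^{r-r_0}\cO_{\C_p}))$. By Lemma \ref{lemma:P}, one more application of $P(A_1)$ makes this a coboundary, which is trivial at $(\gamma,o)$. On the other hand, the coboundary of a function of bidegree $(m_1,m_2)$ has the value $\omega^{m_2-m_1}$ at $(\gamma,x)$. Therefore
\begin{equation}
\label{eqn:error}
\log\big(P(A_1)^2E_j\big)(\gamma)_o(x)\equiv-e_j\log\omega \pmod{p^{r-r_0}},
\end{equation}
where $e_j$ is the difference of the two degrees of $(P(A_1)\Pi)_o$.

We claim that $e_j$ converges to a rational number. The total mass of $\sigma_i(w_0)$ is $H_j(A_i)w_0$, where $H_j(A)$ is $A-p-1$ times the operator of summation over a ball of radius $j$. Explicitly, with $T=\alpha+\beta$ and $\alpha\beta=p$,
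$$ H_j(T)=\frac{(\alpha^2-1)(1-\beta)\,\alpha^j-(\beta^2-1)(1-\alpha)\,\beta^j}{\alpha-\beta}.$$
Thus $e_j$ is the value at $o$ of
$$ P(A_1)\,\frac{H_j(A_1)-H_j(A_2)}{A_1-A_2}\,w_1, \qquad\mbox{where } w_1=(A_1-A_2)w_0.$$
By \eqref{eqn:laplace}, $w_1$ is $\Gamma$-invariant, so it depends only on the parities of $a$ and $b$. On such functions the $A_i$ are diagonalisable over $\Q$, with eigenvalues $\pm(p+1)$. At these points $(\alpha,\beta)=\pm(1,p)$, and the coefficient of $\alpha^j$ vanishes. So the values and first derivatives of $H_j$ there converge $p$-adically to rational numbers, as $j\to\infty$ through odd integers. This proves the claim.

Finally, since $P$ is even, \eqref{eqn:recursion} writes $P(A_1)^2R_{2k+1}$ as a product of fixed powers of the $R_{2(k+i)+1}$, with exponents adding up to $P(p+1)^2\neq0$. The proposition follows from \eqref{eqn:R-at-x} and \eqref{eqn:error}.
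\end{proof}

\section{The definite product}
\label{sec:definite}

Choose a prime $\ell\neq p$ such that $L_0\otimes\Z_\ell$ is a self-dual $\cO_K$-module. Choose an element $t\in(\cO_K\otimes\Z_\ell)^\times$ of norm one which does not lie in $K$. Let $L_2=\ell^n\cO_K[1/p]$, with the norm form. Write $D_2$ for its discriminant module, on whose $\ell$-part $t$ acts, and $\theta_\beta$ for its theta series. Then
$$ h^\flat_\beta=\theta_{t\beta}-\theta_\beta$$
is a cusp form of weight one and type $D_2$, killed by $T_p$. Let $f^\flat$ be an input for $D^\flat=D_0\oplus D_2$ with rational coefficients. It will be replaced by a positive multiple whenever this is convenient. In particular, the coefficient $c^\flat(m,\beta)$ of $q^{-m}$ in $f^\flat_\beta$, for $m>0$, and the constant term $-\kappa$ of $f^\flat_0$ are taken to be even integers.

Let $B=K\oplus jK$ be the definite quaternion algebra with $j^2=-1/a_0$, equipped with the form $a_0\Nrd$. It contains $L^\flat=L_0\oplus jL_2$, and $c^\flat$ defines a function on $B$ as before. Identify $\cO_{K_p}\oplus j\cO_{K_p}$ with $M_2(\Z_p)$. Let $\tau\in\C_p^2$ be a vector on which $K\subset B$ acts through $K\subset\C_p$, scaled so that $\det(j\tau,\tau)=1$. For $v=v_0+jv_2\in B$, put $v(z)=\det(z,v\tau)$. With $z_0=j\tau$, we have
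\begin{equation}
\label{eqn:local}
v(z_0-\zeta\tau)=v_0+\zeta v_2.
\end{equation}
For a lattice $\cL\subset\Q_p^2$, let $\Lambda_\cL$ be the set of $v\in M_2(\Q_p)$ mapping $\cL_0=\Z_p^2$ into $\cL$, and set
$$ R_\cL(z)=\prod_{v\in B\cap\Lambda_\cL}v(z)^{c^\flat(v)}.$$
Fix a vector $z_*$ whose direction is not in $\mathbb{P}^1(K_p)$. Then $v(z_*)\neq0$ for every non-zero $v\in M_2(\Q_p)$.

\begin{lemma}
\label{lemma:convergence}
The functions $R_{p^{-k}\cL}(z)/R_{p^{-k}\cL}(z_*)$ converge to a meromorphic function $\Psi$ on $\cH_p$, homogeneous of degree $\kappa$ and independent of $\cL$. Its divisor is $\sum c^\flat(v)[v\tau]$.
\end{lemma}
\begin{proof}
Suppose that $\cL$ has volume $p^i\geq1$. Then $\Lambda_\cL$ is self-dual for $p^iQ$. The theta series of its vectors of $p$-integral norm is thus the image under $U^i$ of a form of level prime to $p$, and lies on $\Gamma_0(p)$. By \eqref{eqn:residue}, $R_\cL$ has degree $\kappa$.

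Now let $\cL\subset\cL'$ have index $p$, with $\cL$ of volume $p^i\geq p$. The quotient $R_{\cL'}/R_\cL$ is a product over vectors $v\in\Lambda_{\cL'}-\Lambda_\cL$ of integral norm. For each of them, $\cL''=v\cL_0+p^i\cL'$ has the form $\Z_pu+p^i\cL'$ with $u\in\cL'-\cL$. The vectors giving a fixed $\cL''$ are those of $\Lambda_{\cL''}-\Lambda_{\cL''\cap\cL}$, and $\cL''\cap\cL$ has volume one. Their total exponent is therefore $\kappa-\kappa=0$.

For these $v$, the vector $v\tau$ is congruent to a unit multiple of $u$ modulo $p^i\cL'$, because the reduction of $\tau$ is not in a rational direction. Hence $R_{\cL'}/R_\cL$ is a constant times $1+O(p^{i-r})$ on $\cA_r([\cL'])$. Any two lattices are joined by a chain of inclusions of index $p$. Scaling such a chain by $p^{-k}$ proves the lemma.
\end{proof}

Let $B^1$ be the group of elements of norm one in $B$, and let $\Gamma^\flat$ be the subgroup which preserves $L^\flat$ and acts trivially on $D^\flat$ by left multiplication.

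\begin{lemma}
\label{lemma:constants}
For every $b\in B^1$,
$$ \log R_{p^{-k}b^{-1}\cL_0}(z_*)-\log R_{p^{-k}\cL_0}(z_*)\rto0.$$
After replacing $f^\flat$ by a multiple, $\Psi$ is invariant under $\Gamma^\flat$.
\end{lemma}
\begin{proof}
The sequence is $\{f^\flat,\bU^kX\}$, where $X$ is the form \eqref{eqn:p-adic-theta} attached to
$$ \Phi_p(v)=\big(1_{\Lambda_{b^{-1}\cL_0}}(v)-1_{\Lambda_{\cL_0}}(v)\big)\log v(z_*).$$
This function is continuous, since it vanishes near $0$. The defect of $X$ is the difference of the theta series of two self-dual lattices, which lies in $S_2$. So Lemma \ref{lemma:vanishing} gives the first claim. Since the two products have the same degree, the argument is valid for every branch of the logarithm.

If $b\in\Gamma^\flat$, then $R_\cL(bz)=R_{b^{-1}\cL}(z)$. So $\Psi(bz)/\Psi(z)$ is a constant, which by the first claim is killed by every branch of the logarithm. It is therefore a root of unity. The second claim follows because $\Gamma^\flat$ is finitely generated.
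\end{proof}

Left multiplication by $\bar t$ acts on $D_0\oplus D_2$ as $(1,t)$. By strong approximation, there is a $b\in B^1$ which preserves $L^\flat$ and acts in the same way. The function
$$ \rho(z)=\Psi(b^{-1}z)/\Psi(z)$$
is homogeneous of degree zero, and does not depend on the choice of $b$.

\begin{proposition}
\label{prop:definite}
Assume that $\sum_{\beta_2}f^\flat_{0,\beta_2}h^\flat_{\beta_2}$ has constant term zero. Then $\rho$ has no zero or pole at $z_0$, and
$$ \{f^\flat,\bU^k(\theta'\otimes h^\flat)\}\rto\log\rho(z_0)-\log d^\flat,$$
where $d^\flat\in K^\times$ depends only on the components $f^\flat_{0,\beta_2}$.
\end{proposition}
\begin{proof}
Consider the finite product
$$ \rho_k(z)=\frac{R_{p^{-k}b^{-1}\cL_0}(b^{-1}z)}{R_{p^{-k}\cL_0}(z)}=\prod_{v\in B\cap p^{-k}M_2(\Z_p)}v(z)^{c^\flat(b^{-1}v)-c^\flat(v)}.$$
The factors with $v_0=0$ do not depend on $k$, and their total exponent is the constant term in the hypothesis. By \eqref{eqn:local}, they multiply to a constant $d^\flat\in K^\times$. The logarithm at $z_0$ of the remaining factors is $\{f^\flat,\bU^k(\theta'\otimes h^\flat)\}$. By Lemma \ref{lemma:convergence}, $\rho_k/\rho$ is the product of a function tending to $1$ near $z_0$ with the constant $R_{p^{-k}b^{-1}\cL_0}(z_*)/R_{p^{-k}\cL_0}(z_*)$. Now apply Lemma \ref{lemma:constants}.
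\end{proof}

The algebraicity of $\rho(z_0)$ comes from the theorem of \v{C}erednik and Drinfeld \cite{BC}. For a small open compact subgroup $\mathsf{U}\subset(B\otimes\A)^\times$, let $Sh_{\mathsf U}$ be the Shimura curve over $\Q$ attached to the quaternion algebra obtained from $B$ by interchanging the invariants at $p$ and $\infty$, with level $\mathsf U$ away from $p$ and maximal level at $p$. Then
$$ Sh_{\mathsf U}(\C_p)=B^\times\backslash\big(\cH_p\times\Z\times(B\otimes\A)^\times/\mathsf{U}\big),$$
where $B^\times$ acts on $\Z$ through $\ord_p\Nrd$, and the right translations are defined over $\Q$. The points $[\tau,i,g]$ have complex multiplication by $K$ (see \cite[\S5]{BeD}). By the main theorem of complex multiplication, each $\sigma\in\Aut(\C_p/K)$ acts on them by
\begin{equation}
\label{eqn:cm}
\sigma[\tau,i,g]=[\tau,i,sg]
\end{equation}
for some $s\in(K\otimes\A)^\times$. The class of $s$ corresponds to $\sigma$ under the Artin map, up to an inversion or conjugation which depends only on conventions.

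Put $\nu=\nu(\sigma)=s/\bar s$. Let it act on $V_0\otimes\A$ by multiplication, and trivially on the complementary planes $V_1$ and $jK$. Composition with $\nu$ transports $c$, $c^\flat$ and $f^\flat$ to data $c_\nu$, $c^\flat_\nu$ and $f^\flat_\nu$ for the lattice $\nu^{-1}L_0$ in place of $L_0$. Let $\Psi_\nu$ and $\rho_\nu$ be the resulting functions.

\begin{proposition}
\label{prop:galois}
Keep the hypothesis of Proposition \ref{prop:definite}, and suppose that both $\Psi$ and $\Psi_\nu$ are invariant as in Lemma \ref{lemma:constants}. Then $\sigma(\rho(z_0))=\rho_\nu(z_0)$. In particular, $\rho(z_0)$ lies in a ring class field of $K$ of conductor prime to $p$.
\end{proposition}
\begin{proof}
The points $[z,0,1]$ form a component $C_{\mathsf U}=(B^1\cap\mathsf U)\backslash\cH_p$ of $Sh_{\mathsf U}$. On it, $\Psi(z)\det(z,dz)^{-\kappa/2}$ is a rational pluridifferential, with divisor
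$$ \sum_{v\in(B^1\cap\mathsf U)\backslash B^\times}c^\flat(v)\,[\tau,-\ord_p\Nrd v,v^{-1}].$$
By strong approximation, the classes $v$ of a given norm may equally be taken in $B\otimes\A$, modulo the elements of norm one in $\mathsf U$.

Let $\tilde\sigma$ be $\sigma$ followed by right translation by $\bar s^{-1}$. By \eqref{eqn:cm}, it sends the point indexed by $v$ to the point indexed by $\bar svs^{-1}$. In particular it fixes $z_0$, which is indexed by $j$, and maps $C_{\mathsf U}$ to $C_{\bar s\mathsf U\bar s^{-1}}$. Since
$$ \bar s^{-1}(v_0+jv_2)s=\nu v_0+jv_2,$$
it carries the divisor of $\Psi$ to that of $\Psi_\nu$. So it carries the first pluridifferential to a constant multiple of the second.

The map $z\mapsto b^{-1}z$ is right translation by $\bar t$, which commutes with $\tilde\sigma$. The constant therefore cancels in the quotient defining $\rho$, and $\tilde\sigma$ carries $\rho$ to $\rho_\nu$. Evaluating at $z_0$ gives the first assertion.

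Choose $m$ prime to $p$ with $m\cO_KL_0^\vee\subset L_0$. If $\sigma$ fixes the ring class field of conductor $m$, then $s$ can be taken to be a unit congruent to an integer modulo $m$. In that case $f^\flat_\nu=f^\flat$, so $\sigma$ fixes $\rho(z_0)$.
\end{proof}

\section{Special values}
\label{sec:values}

Two more lemmas are needed to connect the products of the last two sections. Both use the fact that spaces of forms for a Weil representation are stable under the action of $\Aut(\C)$ on Fourier coefficients, and hence have rational bases (cf.~\cite{McG}).

\begin{lemma}
\label{lemma:input}
If $c$ satisfies $(\dag)$, there are a polynomial $P_1\in\Z[T]$ with $P_1(1)\neq0$ and an input $f$ for $D$, with rational coefficients, such that $\{f,X\}=c(P_1(\bU)X)$ for all $X$ with only positive exponents.
\end{lemma}
\begin{proof}
Consider the space of holomorphic weight two forms of type $D$ on $\Gamma_0(p)$ with no constant term at $\infty$. The eigenvalues of $\bU$ have absolute value $p^2$ on its Eisenstein series and $p$ on its $p$-old cusp forms, while $\bU=1$ on the $p$-new ones. So $c\circ P_1(\bU)$ annihilates the whole space, for a suitable $P_1$. By Serre duality, this functional is the polar part of an input $f$. It is unique, and hence rational.
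\end{proof}

\begin{lemma}
\label{lemma:embedding}
If the exponent $n$ defining $L_2$ is large enough, there is an input $f^\flat$ for $D^\flat$ with rational coefficients which satisfies \eqref{eqn:same-product}.
\end{lemma}
\begin{proof}
Because $t\notin K$, the least norm of an element of $\cO_K$ congruent to $t$ modulo $\ell^n$ tends to infinity with $n$. If $\beta$ is the class of $1$, then $h^\flat_\beta/q$ therefore tends to $1$ uniformly on the standard fundamental domain of $\SL_2(\Z)$. If $\beta$ is the class of $\ell^{-n}$, then $h^\flat_\beta$ has leading term $q^{\ell^{-2n}}$ for large $n$. The span of the $h^\flat_\beta$ is stable under $\SL_2(\Z)$. So these forms have no common zero in the upper half plane, and their common order of vanishing at each cusp is at most $\ell^{-2n}$.

The left-hand sides of \eqref{eqn:same-product} vanish at the cusps above $0$ to a positive order, which exceeds $\ell^{-2n}$ for large $n$. The complement in $X_0$ of the cusps above $\infty$ is affine. Hence each left-hand side is a combination of the $h^\flat_\beta$ with admissible coefficients. Averaging over $\SL_2(\Z/N\Z)$ gives an input satisfying \eqref{eqn:same-product}. These linear equations are rational, so they have a rational solution.
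\end{proof}

The main theorem can now be proved. Let $u_F$ be a fundamental unit of $F$.

\begin{theorem}
\label{thm:main}
Let $J$ be a $p$-adic Borcherds product for a quadratic space of signature $(3,1)$, with divisor $\sD_c$. Let $x$ be a regular small CM point whose reflex field $K$ is unramified at $p$.
\begin{itemize}
\item[(a)] The number $J[x]$ is algebraic, and a power of it lies in a ring class field of $K$ of conductor prime to $p$.
\item[(b)] Let $\sigma\in\Aut(\C_p/K)$ and $\nu=\nu(\sigma)$. If $J_\nu$ is a cocycle with divisor $\sD_{c_\nu}$, evaluated at $x$ by means of the same element $\gamma$, then
$$ \sigma(J[x])=J_\nu[x] \qquad\mbox{in } (\bar\Q^\times\otimes\Q)/p^\Q u_F^\Q.$$
\end{itemize}
\end{theorem}
\begin{proof}
Let $f$ and $f^\flat$ be given by Lemmas \ref{lemma:input} and \ref{lemma:embedding}. After multiplying them and $P_1$ by a common integer, the results of \S\ref{sec:definite} apply to $f^\flat$. By \eqref{eqn:same-product}, and since $\bU h=h$, the constant term of $\sum f^\flat_{0,\beta_2}h^\flat_{\beta_2}$ equals
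$$ P_1(1)\sum_{v\in V_1/\gamma^\Z}c(v)s(v)=P_1(1)\sum_{v\in V_1}n_v(\gamma).$$
This vanishes because $x$ is regular. Proposition \ref{prop:indefinite}, Corollary \ref{cor:product} and Proposition \ref{prop:definite} now give
\begin{equation}
\label{eqn:final}
P_1(1)\big(\log J[x]+e\log\omega-\log d\big)=\log\rho(z_0)-\log d^\flat.
\end{equation}
The kernel of $\log$ consists of the elements having a power in $p^\Z$. The unit $\omega^2$ lies in $FK$, which is contained in a ring class field of $K$ of conductor prime to $p$. So (a) follows from Proposition \ref{prop:galois}.

The same argument applies to $J_\nu$, with the transported inputs $f_\nu$ and $f^\flat_\nu$. The quantities $P_1$, $d$ and $d^\flat$ are unchanged, since $\nu$ acts trivially on $V_1$ and $jK$, and $\sigma$ fixes $d$ and $d^\flat$. Part (b) follows by comparing the two instances of \eqref{eqn:final}, using the relation $\sigma(\rho(z_0))=\rho_\nu(z_0)$.
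\end{proof}

\begin{remark}
The powers of $u_F$ cannot be removed from part (b). If $\ell$ is a $\Q_p$-rational linear form, then $g\mapsto\ell(g^{-1}z_1)/\ell(z_1)$ is a cocycle with trivial divisor whose value at $x$ is $\omega^{-1}$. Thus the divisor of $J$ determines $J[x]$ at best up to such powers.
\end{remark}

\begin{remark}
Since the proof passes through $\log$, it gives no control on roots of unity, and it does not show that $J[x]$ itself lies in the predicted class field. Hypothesis $(\dag)$ enters only through Lemma \ref{lemma:input}. We have not examined whether every rigid meromorphic cocycle has a power satisfying it.
\end{remark}

\end{document}
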